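# The Bochner–Eells–Sampson inequality between singular spaces, with Hessian and curvature terms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a harmonic map $u$ from an open subset of an $\mathrm{RCD}(K,N)$ space to a locally $\mathrm{CAT}(\kappa)$ space satisfies
$$\tfrac12\Delta|du|^2\ \ge\ |\nabla du|^2+K|du|^2-\kappa\big(|du|^4-|g|^2\big).$$
Here $g$ is the pull-back metric and $|du|^2=\operatorname{tr}g$ is the energy density. The Hessian term is defined by a Taylor remainder. It equals the classical term for smooth spaces, and it vanishes only if $u$ is totally geodesic. For $\mathrm{CAT}(0)$ targets we also prove the Bochner inequality for arbitrary Sobolev maps, in its semigroup form.

## 1. Introduction

Let $u$ be a harmonic map from a Riemannian manifold with $\mathrm{Ric}\ge K$ to one with sectional curvature at most $\kappa$. The formula of Eells and Sampson [ES] gives the inequality in the abstract. It underlies their rigidity theorem and the Liouville theorem of Schoen and Yau [SY].

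Sinaei [Si] extended the Schoen–Yau theorem to smooth pseudomanifolds with nonnegative synthetic Ricci curvature. No Bochner formula was available for singular targets, and for these she assumed in addition that $|du|\in L^1$.

### Previous results

For a **smooth source**, Korevaar and Schoen [KS] proved $\Delta|du|^2\ge-C|du|^2$ for $\mathrm{CAT}(0)$ targets. Freidin [Fr] and Freidin–Zhang [FZ] obtained the Ricci and target curvature terms, but no Hessian term. Zhang, Zhong and Zhu [ZZZ] proved an inequality for the pointwise Lipschitz constant $\operatorname{lip}u$, which is the operator norm of $du$.

For a **singular source**, Zhang and Zhu [ZZ] proved Lipschitz regularity on Alexandrov spaces. Gigli [G2] and Mondino–Semola [MS] proved it on $\mathrm{RCD}(K,N)$ spaces, together with an inequality for $\operatorname{lip}u$. The version in [MS], for $\mathrm{CAT}(0)$ targets, is
$$\tfrac12\Delta(\operatorname{lip}u)^2\ge|\nabla\operatorname{lip}u|^2+K(\operatorname{lip}u)^2 .$$
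Gennaioli [Ge] treated $\mathrm{CAT}(\kappa)$ targets, and Han–Zhang–Zhu [HZZ] treated the heat flow. These inequalities also concern $\operatorname{lip}u$ rather than the energy density; see [HW] for the effect of this distinction.

Gigli [G2, §1] asked two questions:

1. Does $\frac12\Delta|du|^2\ge K|du|^2$ hold for the energy density?
2. Is there a version for maps that are not harmonic?

Mondino and Semola [MS, §1] pointed out that the full formula could not be stated, for lack of a notion of Hessian. We address these three problems.

### Setting

Throughout, $(X,d,m)$ is an $\mathrm{RCD}(K,N)$ space with $N<\infty$, full support and essential dimension $n\ge1$. This includes complete Riemannian polyhedra satisfying $\mathrm{CD}(K,N)$. Integrals are taken with respect to $m$. The heat semigroup is $P_t=\exp(t\Delta)$, with kernel $p_t$.

For $\Omega\subset X$ open, $\mathcal D(\Omega)$ is the algebra of compactly supported Lipschitz functions on $\Omega$ with bounded Laplacian. Its nonnegative elements form $\mathcal D_+(\Omega)$.

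The target $Y$ is locally $\mathrm{CAT}(\kappa)$, with $\kappa\in\mathbb R$: each point is the centre of a closed ball that is a complete $\mathrm{CAT}(\kappa)$ space. A map $u:\Omega\to Y$ is *harmonic* if it is locally Lipschitz and locally minimizes the Korevaar–Schoen energy. The Lipschitz condition is automatic for minimizers with values in a $\mathrm{CAT}(0)$ space or a small $\mathrm{CAT}(\kappa)$ ball [G2, MS, Ge].

Let $g$ be the pull-back metric, recalled in §2. We write
$$|du(\xi)|^2=g(\xi,\xi),\qquad e=e(u)=|du|^2=\operatorname{tr}g,\qquad |g|^2=\operatorname{tr}(g^2).$$

### The Hessian

Put $D(x,y)=d_Y(u(x),u(y))$ and $F=D^2/2$. For a tangent vector $\xi$ at $x$, define $R\ge0$ by
$$R(x,y;\xi)^2=D(x,y)^2+2\langle\nabla_xF(x,y),\xi\rangle+g_x(\xi,\xi).\tag{1}$$
The right side is nonnegative by (M1) below. When $Y$ is a manifold,
$$R=\big|\exp_{u(x)}^{-1}u(y)-du_x(\xi)\big|.$$

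As a substitute for $\exp_x^{-1}y$ we use
$$v_t(x,y)=2t\,\nabla_x\log p_t(x,y),$$
which equals $y-x$ on $\mathbb R^n$. Thus $R_t(x,y)=R(x,y;v_t(x,y))$ is the remainder in the first-order Taylor expansion of $u$. On compact subsets of $\Omega$, for small $t$ and $T$, set
$$H_t(x)=\frac1{2t^2}\int_{B(x,t^{1/4})}R_t(x,y)^2\,p_t(x,y)\,dy,\qquad \bar H_T=\frac1T\int_0^TH_t\,dt .$$

**Definition.** The *Hessian energy* $|\nabla du|^2$ is the smallest Radon measure $\mu$ on $\Omega$ such that
$$\limsup_{T\to0}\int\eta\,\bar H_T\le\int\eta\,d\mu\qquad\text{for all }0\le\eta\in C_c(\Omega).$$

If any such $\mu$ exists, there is a smallest one. It is the supremum, in the lattice of measures, of the weak limit points of $\bar H_T\,m$.

### Results

**Theorem A.** *Let $u:\Omega\to Y$ be harmonic. Then $|\nabla du|^2$ exists, and for all $\eta\in\mathcal D_+(\Omega)$,*
$$\frac12\int|du|^2\Delta\eta\ \ge\ \int\eta\,d|\nabla du|^2+\int\eta\Big(K|du|^2-\kappa\big(|du|^4-|g|^2\big)\Big).\tag{2}$$
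*If $\kappa\le0$, then also $|du|\in W^{1,2}_{\rm loc}(\Omega)$ and, weakly,*
$$\tfrac12\Delta|du|^2\ge\big|\nabla|du|\big|^2+K|du|^2.\tag{3}$$

**Theorem B.** *Let $u:\Omega\to Y$ be harmonic.*

1. *If $X$ and $Y$ are Riemannian manifolds and $m$ is the volume, then $|\nabla du|^2$ is $m$ times the squared Hilbert–Schmidt norm of the second fundamental form of $u$.*
2. *If $Y=\mathbb R$, then $|\nabla du|^2\ge|\mathrm{Hess}\,u|_{\rm HS}^2\,m$, where $\mathrm{Hess}$ is the Hessian of [G1].*
3. *If $|\nabla du|^2=0$, then $u$ is totally geodesic: it maps every geodesic in $\Omega$ to a local geodesic of constant, possibly zero, speed.*

Theorem A answers Gigli's first question. To my knowledge, its Hessian term is new even for $X=\mathbb R^n$.

Now let $Y$ be a complete $\mathrm{CAT}(0)$ space with base point $o$. Let $L^2(X;Y)$ be the space of maps with $d_Y(u,o)\in L^2$. The energy $E=\frac12\int e$ has a gradient flow on this space, the harmonic map heat flow [Ma].

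**Theorem C.** *For every $u_0\in L^2(X;Y)$ of finite energy, the heat flow $(u_s)$ satisfies*
$$|du_s|^2\le\exp(-2Ks)\,P_s|du_0|^2\quad\text{a.e., for every }s>0.$$

Consequently, for every such $u_0$ and every $\eta\in\mathcal D_+(X)$,
$$\frac12\int|du_0|^2\Delta\eta\ \ge\ K\int\eta|du_0|^2+\limsup_{s\to0}\int\eta\,\frac{|du_s|^2-|du_0|^2}{2s}.$$
In the smooth case the last term is $\int\eta\langle\nabla\tau(u_0),du_0\rangle$, where $\tau$ is the tension field. So Theorem C answers Gigli's second question in semigroup form.

**Corollary D.** *Let $u:\Omega\to Y$ be harmonic.*

1. *Suppose $\kappa\le0\le K$ and $|du|$ is constant. Then $u$ is totally geodesic. Moreover $g=0$ if $K>0$, and $g$ has rank at most one if $\kappa<0$.*
2. *Suppose $\kappa\le0\le K$, $\Omega=X$, and $u$ has finite energy. Then $|du|$ is constant, so part 1 applies. If $X$ is noncompact, $u$ is constant.*
3. *If $g=\mathrm{Id}$, then $|\nabla du|^2\le n\big((n-1)\kappa-K\big)m$. Hence $K\le(n-1)\kappa$, and equality forces $u$ to be totally geodesic.*

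Part 2 contains the Eells–Sampson rigidity theorem and the Schoen–Yau theorem, without the additional hypotheses of [Si]. Its noncompact case can also be deduced from [G2, MS]. Part 3 is the Gauss inequality for minimal isometric immersions.

The Hessian is defined here only through its norm. We do not claim that $\bar H_T\,m$ converges, or that $|\nabla du|^2$ is absolutely continuous.

### Method

We approximate the energy density using the heat kernel, as in [St, MS], and compute the Laplacian of the approximation. We control the cross term by expanding the square (1), as in the proof of the Cramér–Rao inequality. The constant $K$ enters through the reverse Poincaré inequality, which bounds the Fisher information of the heat kernel.

## 2. Preliminaries

We fix a measurable orthonormal frame of the tangent module, so vector fields are $\mathbb R^n$-valued functions. Partial gradients such as $\nabla_xF$ are taken jointly measurable. We write $O(t^\infty)$ for a quantity that is $O(t^k)$ for every $k$.

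The algebra $\mathcal D(\Omega)$ contains cutoff functions [MN, Lemma 3.1]. Hence it admits partitions of unity and is dense in $C_c(\Omega)$.

We use the following known facts about $X$.

**(H1)** [JLZ, Da] The kernel $p_t$ is symmetric, has mass one, and satisfies $\Delta_xp_t=\partial_tp_t$. For $t\le1$, with $V=m(B(x,\sqrt t))$ and $d=d(x,y)$,
$$p_t\ge\frac{\exp(-d^2/3t)}{CV},\qquad p_t+\sqrt t\,|\nabla_xp_t|+t|\partial_tp_t|\le\frac{C\exp(-d^2/5t)}V .$$
In particular $\int d^kp_t\,dy=O(t^{k/2})$. The integrals of $p_t$, $|\nabla p_t|$ and $|\nabla_xp_t|^2/p_t$ over $\{d\ge t^{1/4}\}$ are $O(t^\infty)$.

**(H2)** [AGS, Sa] Put $c_t=K/(\exp(2Kt)-1)$, or $c_t=1/(2t)$ if $K=0$. Then
$$|\nabla P_tf|\le\exp(-Kt)P_t|\nabla f|,\qquad|\nabla P_tf|^2\le c_t\big(P_t(f^2)-(P_tf)^2\big).$$

**(H3)** [MN, BS, AHT, Ch] At almost every point, the normalized blow-ups of $X$ converge to $\mathbb R^n$, and the heat kernels converge locally uniformly to the Euclidean one. Any finitely many given Lipschitz functions blow up almost everywhere to linear functions, with the same inner products of gradients.

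Let $u$ be a Sobolev map into a complete $\mathrm{CAT}(\kappa)$ space. By [GTy, §§3–6] and [DGPS], its squared metric differential is a field $g$ of nonnegative quadratic forms with the following properties.

**(M1)** For every Lipschitz $\varphi:Y\to\mathbb R$, for a.e. $x$ and all $\xi$,
$$|\langle\nabla(\varphi\circ u),\xi\rangle|\le\operatorname{Lip}(\varphi)\,|du(\xi)|.$$
By locality, $\operatorname{Lip}(\varphi)$ may be replaced by the asymptotic Lipschitz constant $\lim_{r\to0}\operatorname{Lip}(\varphi|_{B(u(x),r)})$.

**(M2)** As $r\to0$,
$$\frac{n+2}{r^2\,m(B(x,r))}\int_{B(x,r)}D(x,y)^2\,dy\ \longrightarrow\ e(x)$$
a.e. and in $L^1_{\rm loc}$. The convergence is in $L^1(X)$ for Sobolev maps on $X$. Conversely, an $L^2$ map for which these functions stay bounded in $L^1$ is Sobolev. For real functions, $e(f)=|\nabla f|^2$.

**(M3)** For $U$ open, $\int_Ue(u)$ is lower semicontinuous under $L^2$ convergence.

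### Two situations

We work in one of the following situations.

- **Local.** The set $\Omega$ is bounded and $u$ is Lipschitz. Its values lie in a closed $\mathrm{CAT}(\kappa)$ ball, of diameter less than $\pi/(2\sqrt\kappa)$ if $\kappa>0$. We fix $\eta,\chi\in\mathcal D_+(\Omega)$ with $\chi\le1$ and $\chi=1$ near $\operatorname{supp}\eta$.
- **Global.** Here $\Omega=X$, $\kappa=0$, and $u\in L^2(X;Y)$ has finite energy and values in a closed ball of a $\mathrm{CAT}(0)$ space. We take $\chi=1$ and a Lipschitz function $\eta\ge0$ with $\eta,\Delta\eta\in L^1\cap L^\infty$.

In both situations put
$$A_t(x)=\int\chi(y)F\,p_t\,dy,\qquad J_t(x)=\int\chi(y)\langle\nabla_xF,\nabla_xp_t\rangle\,dy,$$
$$[G]_t=\iint\eta(x)\chi(y)\,G(x,y)\,p_t(x,y)\,dx\,dy .$$

**Lemma 1.** *As $t\to0$, $A_t/t\to e$ in $L^1(\operatorname{supp}\eta)$.*

*Proof.* Compare [MS]. Fix $L$, and consider first the part of $A_t/t$ coming from $d<L\sqrt t$. For a.e. $x$, by (H3), the function $Vp_t$ is uniformly close there to $\omega_n(4\pi)^{-n/2}\exp(-d^2/4t)$, where $\omega_n$ is the volume of the Euclidean unit ball. By (H3) and (M2),
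$$\frac1{tV}\int_{B(x,\lambda\sqrt t)}D^2\,dy\to\frac{\lambda^{n+2}}{n+2}\,e(x)\qquad\text{for every }\lambda>0.$$
Radial integration shows that this part converges a.e. to
$$\frac{e(x)}{2n}\int_{|\xi|<L}|\xi|^2(4\pi)^{-n/2}\exp(-|\xi|^2/4)\,d\xi .$$
It is dominated by a constant times the function in (M2) with $r=L\sqrt t$, so it converges in $L^1$ as well. The displayed limit tends to $e$ as $L\to\infty$.

For the remaining part, use dyadic annuli, the Gaussian bound, and the $L^1$ bound from (M2). Its $L^1$ norm tends to zero as $L\to\infty$, uniformly for small $t$. The region $d>1$ contributes $O(t^\infty)$, because $u$ is an $L^2$ map. ∎

**Lemma 2.** *For a.e. $x$, we have $\int v_t\,p_t\,dy=0$ and*
$$\int v_t\otimes v_t\;p_t\,dy\le4t^2c_t\,\mathrm{Id}=\big(2t-2Kt^2+O(t^3)\big)\mathrm{Id}.$$

*Proof.* We have $\int f(y)v_tp_t\,dy=2t\nabla P_tf(x)$. Taking $f=1$ gives the first claim. By (H2),
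$$\Big(\int f\,\langle\xi,v_t\rangle\,p_t\,dy\Big)^2\le4t^2c_t|\xi|^2\int f^2p_t\,dy .$$
Outside one null set, this holds for all $\xi$ and all $f$ in a countable dense subset of $C_c(X)$. Duality in $L^2(p_t(x,\cdot)m)$ gives the second claim. ∎

Let $\operatorname{sn}$ solve $\operatorname{sn}''+\kappa\operatorname{sn}=0$ with $\operatorname{sn}(0)=0$ and $\operatorname{sn}'(0)=1$. Put $\operatorname{ct}=\operatorname{sn}'/\operatorname{sn}$. The next lemma is the standard variation towards a point; compare [FZ].

**Lemma 3.** *In either situation, let $q$ lie in the target ball, let $f=d_Y(q,u)$, and let $0\le\psi\in\mathrm{Lip}_c(\Omega)$. Let $u^\varepsilon(x)$ be the point of the segment $[q,u(x)]$ at distance $f^\varepsilon=(1-\varepsilon\psi)f$ from $q$. Then*
$$\limsup_{\varepsilon\downarrow0}\int\frac{e(u^\varepsilon)-e}{2\varepsilon}\le-\int\big\langle\nabla\psi,\nabla\tfrac{f^2}2\big\rangle-\int\psi\Big(e+(f\operatorname{ct}f-1)(e-|\nabla f|^2)\Big).$$

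*Proof.* Let $\theta$ be the comparison angle at $q$ between $u(x)$ and $u(y)$. The law of cosines reads
$$\operatorname{sn}^2\frac D2-\operatorname{sn}^2\frac{f(x)-f(y)}2=\operatorname{sn}f(x)\,\operatorname{sn}f(y)\,\sin^2\frac\theta2 .$$
Replacing $u$ by $u^\varepsilon$ does not increase $\theta$. So the left side for $u^\varepsilon$ is at most $k(x)k(y)$ times the left side for $u$, where $k=\operatorname{sn}f^\varepsilon/\operatorname{sn}f$.

In both situations $k$ is continuous, if we set $k=1-\varepsilon\psi$ where $f=0$. By (M2), $u^\varepsilon$ is Sobolev and
$$e(u^\varepsilon)\le|\nabla f^\varepsilon|^2+k^2(e-|\nabla f|^2).$$
Equality holds at $\varepsilon=0$. Integrate, and differentiate the right side at $\varepsilon=0$. ∎

Suppose $u$ minimizes energy in the local situation. Then the left side in Lemma 3 is nonnegative. Taking $q=u(y)$ gives, weakly in $x$ for each $y$,
$$\Delta_xF(x,y)\ge e(x)+S(x,y),\tag{4}$$
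where
$$S=(D\operatorname{ct}D-1)\big(e(x)-|\nabla_xD|^2\big)=-\frac\kappa3\big(D^2e(x)-|\nabla_xF|^2\big)+O(D^4).\tag{5}$$
Lemma 3 also gives $\int\langle\nabla f,\nabla(\psi f)\rangle\le0$. Replacing $\psi$ by $\psi/(f+\delta)$ and letting $\delta\to0$ shows that $f=d_Y(q,u)$ is subharmonic.

**Lemma 4.** *In either situation, suppose (4) holds for some bounded measurable $S$. Put $S^*(x,y)=S(y,x)$. Then*
$$\int A_t\,\Delta\eta\ge\int\eta\,(\partial_tA_t+2J_t+e)+[S]_t+O(t^\infty),\tag{6}$$
$$\int\eta\,\partial_tA_t\ge\int\eta\,P_t(\chi e)+[S^*]_t+O(t^\infty).\tag{7}$$

*Proof.* Fix $y$, and write $p=p_t(\cdot,y)$ and $F=F(\cdot,y)$. The Leibniz rule and $\Delta p=\partial_tp$ give
$$\int pF\,\Delta\eta=-\int\langle\nabla(\eta p),\nabla F\rangle+\int\eta F\,\partial_tp+2\int\eta\langle\nabla F,\nabla p\rangle .$$
By (4), the first term on the right is at least $\int\eta p\,(e+S)$. Multiply by $\chi(y)$ and integrate in $y$. Since $P_t\chi=1+O(t^\infty)$ on $\operatorname{supp}\eta$, this proves (6).

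Next fix $x\in\operatorname{supp}\eta$. The gradient of $\chi$ is supported away from $x$, so
$$\partial_tA_t(x)=\int\chi F\,\Delta_yp_t\,dy=-\int\langle\nabla_y(\chi p_t),\nabla_yF\rangle\,dy+O(t^\infty).$$
Apply (4) with the variables exchanged, and integrate against $\eta$. This proves (7).

In the global situation there are no error terms. The test functions $\eta p$ and $p$ lie in $W^{1,2}\cap L^1\cap L^\infty$, so they are admissible in (4) by a cutoff argument. ∎

## 3. Proof of inequality (2)

By a partition of unity, we may assume that we are in the local situation and that $u$ minimizes energy. With $S$ as in (5), put
$$\alpha(t)=\frac1t\int\eta A_t,\qquad\sigma(t)=\frac1t[S]_t,\qquad L=\int e\,\Delta\eta .$$
The function $\alpha$ is $C^1$ for $t>0$, and $\alpha(0+)=\int\eta e$ by Lemma 1. Since $|S|\le Cd^2$, the function $\sigma$ is bounded.

**Step 1: expanding the square.** By (H1), (1) and Lemma 2,
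$$2t^2\int\eta H_t=[R_t^2]_t+O(t^\infty)\le2t\alpha+4t\int\eta J_t+(2t-2Kt^2)\int\eta e+O(t^3).$$
By (6) and Lemma 1,
$$2\int\eta J_t\le tL-(\alpha+t\alpha')-\int\eta e-t\sigma+o(t).$$
Substitute the second inequality into the first. The terms $2t\alpha$ and $2t\int\eta e$ cancel exactly, which leaves
$$\int\eta H_t\le L-\alpha'(t)-\sigma(t)-K\int\eta e+o(1).\tag{8}$$

**Step 2: averaging in $t$.** We have $|\eta(x)\chi(y)-\eta(y)\chi(x)|\le Cd$, so $[S^*]_t=[S]_t+O(t^{3/2})$. Also
$$\int\eta P_t(\chi e)=\int\chi e\,P_t\eta=\alpha(0+)+tL+o(t).$$
Thus (7) gives $(t\alpha)'\ge\alpha(0+)+t(L+\sigma)+o(t)$. Integrating over $(0,T)$ yields
$$\frac{\alpha(T)-\alpha(0+)}T\ge\frac L2+\frac1{T^2}\int_0^Tt\sigma\,dt+o(1).$$
Now average (8) over $(0,T)$ and use this bound:
$$\int\eta\bar H_T\le\frac L2-K\int\eta e-\frac1T\int_0^T\sigma\,dt-\frac1{T^2}\int_0^Tt\sigma\,dt+o(1).\tag{9}$$
In particular $\int\eta\bar H_T$ is bounded.

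**Step 3: the curvature term.** We claim that
$$\frac1T\int_0^T|\sigma-\sigma_0|\,dt\to0,\qquad\text{where }\ \sigma_0=-\frac{2\kappa}3\int\eta\,(e^2-|g|^2).\tag{10}$$

Write $\|G\|^2=t^{-1}[\,|G|^2]_t$ and $\delta(t)=\|R_t\|$. Then $\delta(t)^2=2t\int\eta H_t+O(t^\infty)$. By Step 2, $T^{-1}\int_0^T\delta^2\,dt=O(T)$.

Regard $g$ as an endomorphism. We have the pointwise inequalities
$$\big|D-|du(\xi)|\big|\le R,\qquad|\nabla_xF+g\xi|\le\sqrt e\;R.\tag{11}$$
The first follows from (M1). The second holds because, for every $\zeta$,
$$0\le R(x,y;\xi+\zeta)^2\le R(x,y;\xi)^2+2\langle\nabla_xF+g\xi,\zeta\rangle+e|\zeta|^2 .$$

The norms $\|D\|$, $\|du(v_t)\|$, $\|\nabla_xF\|$ and $\|gv_t\|$ are bounded. Since $\|D\|^2=2\alpha(t)$, (11) gives
$$\|du(v_t)\|^2=2\int\eta e+o(1)+O(\delta),\qquad\|\nabla_xF\|^2=\|gv_t\|^2+O(\delta).$$

By Lemma 2, the matrix
$$N_t=4tc_t\,\mathrm{Id}-t^{-1}\int\chi\,v_t\otimes v_t\,p_t\,dy$$
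is nonnegative. Since $4tc_t\to2$, the estimate for $\|du(v_t)\|^2$ says that $\int\eta\operatorname{tr}(gN_t)=o(1)+O(\delta)$. As $0\le g^2\le Cg$, the same bound holds for $\int\eta\operatorname{tr}(g^2N_t)$. Hence
$$\|\nabla_xF\|^2=2\int\eta|g|^2+o(1)+O(\delta).$$
Finally, $t^{-1}[D^2e(x)]_t\to2\int\eta e^2$ by Lemma 1. So (5) gives $\sigma=\sigma_0+o(1)+O(\delta)$, which proves (10).

**Step 4: conclusion.** By (10), the two $\sigma$-terms in (9) together tend to $-\frac32\sigma_0$. Therefore
$$\limsup_{T\to0}\int\eta\bar H_T\le\frac12\int e\,\Delta\eta-\int\eta\big(Ke-\kappa(e^2-|g|^2)\big).$$
The right side is a linear functional of $\eta$ that is nonnegative on $\mathcal D_+(\Omega)$. It is therefore given by a Radon measure $\mu$. By density, $\mu$ is admissible in the definition of the Hessian energy. So $|\nabla du|^2$ exists and is at most $\mu$, which is (2). ∎

## 4. Proof of Theorem B

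### Part 1: smooth spaces

Let $\xi=\exp_x^{-1}y$. The short-time expansion of the heat kernel gives $v_t=\xi+O(t|\xi|+t^2)$ near the diagonal. By Taylor's formula,
$$R_t=\tfrac12|\nabla du(\xi,\xi)|+O(|\xi|^3+t|\xi|+t^2).$$
For a centred Gaussian vector $\xi$ with covariance $2t\,\mathrm{Id}$,
$$\mathbb E\,|\nabla du(\xi,\xi)|^2=4t^2\big(2|\nabla du|_{\rm HS}^2+|\operatorname{tr}\nabla du|^2\big).$$
The trace vanishes because $u$ is harmonic. Hence $H_t\to|\nabla du|^2_{\rm HS}$ locally uniformly. ∎

**Remark.** If $X$ is a Riemannian manifold and $Y$ is any locally $\mathrm{CAT}(\kappa)$ space, then (2) holds with $\langle\mathrm{Ric},g\rangle$ in place of $K|du|^2$. This adds the Hessian term to the formula of [Fr, FZ].

Indeed, to the next order $v_t=\xi-\frac t3\mathrm{Ric}\,\xi$, and the law of $\xi$ has density $1-\frac1{12}\mathrm{Ric}(\xi,\xi)+\frac t6\mathrm{Scal}$ relative to the Gaussian. Hence
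$$\int v_t\otimes v_t\,p_t\,dy=2t\,\mathrm{Id}-2t^2\mathrm{Ric}+o(t^2).$$
Use this in Step 1 in place of Lemma 2.

### Part 2: real-valued functions

For a Lipschitz function $f$ on $X$, put
$$W_t(x,y)=f(y)-f(x)-\langle\nabla f(x),v_t(x,y)\rangle.\tag{12}$$
Let $U\Subset\Omega$ be open. Let $f$ be $u$ times a cutoff in $\mathcal D(\Omega)$ that equals one near $\bar U$. Then $R_t=|W_t|$ there. Choose a sequence $t\to0$ along which $\limsup\int_UH_t\le|\nabla du|^2(\bar U)$.

We use the test functions of [Sa, G1]: bounded Lipschitz functions in $D(\Delta)$ whose Laplacian lies in $W^{1,2}\cap L^\infty$. They form an algebra. Let $w$ and $\eta$ be test functions with $\operatorname{supp}\eta\subset U$.

The weight $\omega=\frac12(\eta(x)+\eta(y))(w(y)-w(x))^2$ is symmetric, so the term $f(y)-f(x)$ integrates to zero against $\omega p_t$. Hence $\iint\omega W_tp_t=-t\int\langle\nabla f,Z_t\rangle$, where
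$$Z_t=\eta\big(\nabla P_t(w^2)-2w\nabla P_tw\big)+\nabla P_t(\eta w^2)-2w\nabla P_t(\eta w)+w^2\nabla P_t\eta .$$
We have $Z_0=0$. The Leibniz rule gives, in $L^2$,
$$Z_t/t\to4\operatorname{div}(\eta\nabla w)\nabla w+2\eta\nabla|\nabla w|^2+2\nabla(\eta|\nabla w|^2).$$
The last term is orthogonal to $\nabla f$, because $f$ is harmonic on $U$. By the definition of the Hessian in [G1],
$$t^{-2}\iint\omega W_tp_t\to4\int\eta\,\mathrm{Hess}f(\nabla w,\nabla w).$$
Along our sequence, replacing $\eta(y)$ by $\eta(x)$ in $\omega$ changes the left side by $O(\sqrt t)$, by Cauchy–Schwarz.

Now consider a finite sum $B=\sum\eta_i\nabla w_i\otimes\nabla w_i$, and put
$$G(x,y)=\sum\eta_i(x)\big((w_i(y)-w_i(x))^2-2t|\nabla w_i|^2(x)\big).$$
We have $\int W_tp_t\,dy=P_tf-f=o(t)$ in $L^2(U)$. Using this for the first limit and (H3) for the second,
$$t^{-2}\iint GW_tp_t\to4\int\langle\mathrm{Hess}f,B\rangle,\qquad t^{-2}\iint G^2p_t\to8\int|B|^2 .$$
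Cauchy–Schwarz gives
$$\Big(\int\langle\mathrm{Hess}f,B\rangle\Big)^2\le|\nabla du|^2(\bar U)\int|B|^2.$$
Such $B$ are dense among the symmetric $L^2$ tensors on $U$. So $\int_U|\mathrm{Hess}\,u|_{\rm HS}^2\le|\nabla du|^2(\bar U)$. Exhausting arbitrary open sets by such $U$ proves the claim. ∎

### Part 3: vanishing Hessian

We work in the local situation. Fix $q$ in the target ball and put $f=d_Y(q,u)$.

**Lemma 5.** *For a.e. $(x,y)$ and all $\xi$,*
$$f(y)-f(x)-\langle\nabla f(x),\xi\rangle\ge-R(x,y;\xi).$$

*Proof.* Fix $y$, and put $z=u(y)$, $p=u(x)$ and $\ell=|du_x(\xi)|$. Three cases are immediate:

- On $\{u=q\}$ we have $\nabla f=0$ a.e., so the left side is nonnegative.
- On $\{u=z\}$ we have $R=\ell$, and the claim is (M1).
- If $\ell=0$, then $R=D$, and the claim is the triangle inequality.

In the remaining case let $\gamma=\angle_p(q,z)$. For $\lambda\ge0$, we claim that the asymptotic Lipschitz constant of $d_Y(q,\cdot)-\lambda d_Y(z,\cdot)$ at $p$ is at most $(1+\lambda^2-2\lambda\cos\gamma)^{1/2}$.

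To see this, take a unit speed geodesic leaving a point $p'$ near $p$. By the first variation formula, the right derivative of the function along it is $-\cos\alpha'+\lambda\cos\beta'$, where $\alpha'$ and $\beta'$ are the angles it makes with $[p',q]$ and $[p',z]$. The modulus of this derivative is at most $|\exp(i\alpha')-\lambda\exp(i\beta')|$. Moreover $|\alpha'-\beta'|\le\angle_{p'}(q,z)$, and this angle is upper semicontinuous in $p'$ [BH, Chapter II.3]. The claim follows.

Write $\langle\nabla f,\xi\rangle=-\ell\cos\alpha$ and $\langle\nabla_xD,\xi\rangle=-\ell\cos\beta$, with $\alpha,\beta\in[0,\pi]$. Apply (M1) for all rational $\lambda\ge0$. For a.e. $x$ we obtain
$$(\cos\alpha-\lambda\cos\beta)^2\le1+\lambda^2-2\lambda\cos\gamma\qquad\text{for all }\lambda\ge0 .$$
Optimizing in $\lambda$ gives $\cos\gamma\le\cos(\alpha-\beta)$.

Convexity of $d_Y(q,\cdot)$ on $[p,z]$ gives $f(y)-f(x)\ge-D\cos\gamma$. Therefore
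$$f(y)-f(x)+\ell\cos\alpha\ge\ell\cos\alpha-D\cos(\alpha-\beta)\ge-|D\exp(i\beta)-\ell|=-R.\qquad∎$$

Assume now that $|\nabla du|^2=0$. Fix concentric balls $B_r\subset B_{4r}\Subset\Omega$ with centre $x_*$. Modify $f$ outside a neighbourhood of $\bar B_{4r}$ so that it becomes a compactly supported Lipschitz function on $X$. Define $W_t$ by (12), and let $W_t^-$ be its negative part.

There is a sequence $t\to0$ with $\int_{B_{4r}}H_t\to0$. Along it, by Lemma 5 and (H1),
$$\int_{B_{4r}}\int_X(W_t^-)^2p_t\,dy\,dx=o(t^2).\tag{13}$$

**Lemma 6.** *Let $\mu_0,\mu_1$ be probability measures with bounded densities and compact supports in $B_r$. Let $(\mu_s)$ be the Wasserstein geodesic joining them. Then $s\mapsto\int f\,d\mu_s$ is convex.*

*Proof.* We use the following results on entropic interpolation, due to Gigli and Tamanini [GTa]. For $0<\varepsilon<1$ there are bounded functions $a,b\ge0$, supported in $B_r$, with the properties below. Put
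$$a_s=P_{\varepsilon s}a,\qquad b_s=P_{\varepsilon(1-s)}b,\qquad\rho_s=a_sb_s .$$

- Each $\rho_s$ is a probability density, and $\rho_s\le M$ with $M$ independent of $s$ and $\varepsilon$.
- As $\varepsilon\to0$, $\rho_sm\to\mu_s$ in the Wasserstein distance, uniformly in $s$.
- For $s$ in a compact subset of $(0,1)$, both $|\nabla\log a_s|$ and $|\nabla\log b_s|$ are at most $C\varepsilon^{-1}(1+d(x_*,\cdot))$.

Fix $\lambda>0$. For $t$ in the sequence of (13), take
$$\varepsilon=\sqrt t/\lambda,\qquad h=t/\varepsilon=\lambda\sqrt t .$$
Then $a_{s+h}=P_ta_s$ and $b_s=P_tb_{s+h}$. All estimates below are uniform for $s$ in compact subsets of $(0,1)$.

*Localization.* We have $\iint a(x)p_\varepsilon(x,y)b(y)=1$, so (H1) gives $\|a\|_1\|b\|_1\le C\exp(4r^2/3\varepsilon)$. One of the times $\varepsilon s$ and $\varepsilon(1-s)$ is at most $\varepsilon/2$. At that time, the heat kernel between $B_r$ and $X\setminus B_{3r}$ is at most $C\varepsilon^{-N/2}\exp(-8r^2/5\varepsilon)$. Since $8/5>4/3$,
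$$\int_{X\setminus B_{3r}}\rho_s=O(t^\infty).\tag{14}$$

*Second differences.* Put $\Lambda(s)=\int f\rho_s$ and
$$I_+=\iint a_s(x)b_{s+h}(y)W_t\,p_t,\qquad I_-=\iint b_s(x)a_{s-h}(y)W_t\,p_t .$$
By the definition of $v_t$,
$$I_+=\Lambda(s+h)-\Lambda(s)-2t\int a_s\langle\nabla f,\nabla b_s\rangle,$$
and similarly for $I_-$. Adding the two identities gives
$$\Lambda(s+h)+\Lambda(s-h)-2\Lambda(s)=I_++I_-+2t\int\langle\nabla f,\nabla\rho_s\rangle.\tag{15}$$

*The terms $I_\pm$.* For $x$ in a fixed bounded set and all $y$,
$$|\log b_{s+h}(y)-\log b_{s+h}(x)|\le C\lambda(d+d^2)/\sqrt t .$$
For small $t$, (H1) then gives $P_t(b_{s+h}^2)(x)\le C_\lambda b_{s+h}(x)^2$. Jensen's inequality gives $b_s(x)\ge C_\lambda^{-1}b_{s+h}(x)$. So $P_t(b_{s+h}^2)\le C'_\lambda b_s^2$ on the bounded set.

By Cauchy–Schwarz and (13), the points $x\in B_{4r}$ contribute to $I_+$ at least
$$-C_\lambda''\int_{B_{4r}}\rho_s(x)\Big(\int(W_t^-)^2p_t\,dy\Big)^{1/2}dx=-o(t).$$
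For the other points, use $|W_t|\le2\|f\|_\infty+|\langle\nabla f,v_t\rangle|$. On the bounded set $\operatorname{supp}f$, estimate the second summand by Cauchy–Schwarz and Lemma 2. The total contribution is at most a constant times the integral in (14). Thus $I_+\ge-o(t)$, and likewise $I_-\ge-o(t)$.

*The last term.* Take $\zeta\in\mathrm{Lip}_c(B_{4r})$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_{3r}$. The function $f$ is subharmonic in $B_{4r}$. Testing with $\zeta(M-\rho_s)\ge0$ gives
$$\int\langle\nabla f,\nabla(\zeta\rho_s)\rangle\ge M\int\langle\nabla f,\nabla\zeta\rangle=:-C_0 .$$
The constant $C_0$ does not depend on $\lambda$. The contribution of $(1-\zeta)\rho_s$ is $O(t^\infty)$, by (14) and the bound $|\nabla\rho_s|\le C\rho_s/\varepsilon$ on $\operatorname{supp}f$.

Divide (15) by $h^2=\lambda^2t$ and let $t\to0$. In the sense of distributions on $(0,1)$,
$$\frac{d^2}{ds^2}\int f\,d\mu_s\ge-\frac{2C_0}{\lambda^2}.$$
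Letting $\lambda\to\infty$ proves the lemma. ∎

Suppose $x_0,x_1\in B_r$ are joined by a unique geodesic $\gamma$. Let $\mu_0$ and $\mu_1$ concentrate at these points. Since $X$ is proper, $\mu_s\to\delta_{\gamma(s)}$, so $f\circ\gamma$ is convex.

The space $X$ is non-branching [De]. Hence every interior subsegment of a geodesic is the unique geodesic between its endpoints. By continuity, $f\circ\gamma$ is convex for every geodesic $\gamma$ in $B_r$.

Put $c=u\circ\gamma$, and apply this with $q$ ranging over the points of $c$. By convexity, the quotient
$$Q(s,s')=\frac{d_Y(c(s),c(s'))}{s'-s}$$
does not decrease when the interval $[s,s']$ is enlarged. For $s<s''<s'$, the triangle inequality bounds $Q(s,s')$ by a weighted mean of $Q(s,s'')$ and $Q(s'',s')$. These three numbers are therefore equal. So $Q$ is constant, and $c$ is a constant speed geodesic. ∎

## 5. Nonpositively curved targets

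We use Reshetnyak's inequality, valid in every $\mathrm{CAT}(0)$ space (see [KS, §2.1]):
$$\big|d_Y^2(p,q)-d_Y^2(p,q')-d_Y^2(p',q)+d_Y^2(p',q')\big|\le2\,d_Y(p,p')\,d_Y(q,q').\tag{16}$$

**Lemma 7.** *In the global situation, $|J_t|\le\exp(-Kt)\,|du|\,P_t|du|$ a.e.*

*Proof.* Let $Y_0\subset Y$ be a closed separable set containing $o$ and the essential range of $u$. Put $f_q=\frac12d_Y^2(q,u)$. By (16) and (M1), for a.e. $x$,
$$|\langle\nabla f_q(x)-\nabla f_{q'}(x),\xi\rangle|\le d_Y(q,q')\,|du_x(\xi)|\tag{17}$$
for all $\xi$ and all $q,q'$ in a countable dense subset of $Y_0$. Extend $q\mapsto\nabla f_q(x)$ to $Y_0$ by continuity. Then $\nabla_xF(x,y)=\nabla f_{u(y)}(x)$ for a.e. $(x,y)$.

By (H2), for a.e. $x$,
$$\Big|\int\theta(y)\nabla_xp_t(x,y)\,dy\Big|\le\exp(-Kt)P_t|\nabla\theta|(x)\qquad\text{for all }\theta\in W^{1,2}(X).\tag{18}$$
The null set can be chosen independently of $\theta$, because both sides are continuous on the separable space $W^{1,2}(X)$.

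Fix a point $x$ where (17) and (18) hold. Choose an orthonormal basis $(\xi_i)$ diagonalizing $g_x$, with eigenvalues $\lambda_i^2$ and $\lambda_i\ge0$. By (17) and (M1),
$$\langle\nabla f_q(x),\xi_i\rangle=\lambda_i\Theta_i(q)$$
for a $1$-Lipschitz map $\Theta:Y_0\to\mathbb R^n$. The functions $\theta_i=\Theta_i\circ u-\Theta_i(o)$ belong to $W^{1,2}(X)$, and $\sum|\nabla\theta_i|^2\le e$ by (M2). Since $\int\nabla_xp_t\,dy=0$, (18) gives
$$|J_t(x)|\le\exp(-Kt)\,P_t\Big(\sum_i\lambda_i|\nabla\theta_i|\Big)(x)\le\exp(-Kt)\,|du|(x)\,P_t|du|(x).\qquad∎$$

### Proof of inequality (3)

Work in the local situation. A $\mathrm{CAT}(\kappa)$ ball with $\kappa\le0$ is $\mathrm{CAT}(0)$, so (4) holds with $S=0$.

Let $o$ be the centre of the target ball. Let $\tilde u(x)$ be the point at fraction $\chi(x)$ of the segment from $o$ to $u(x)$, and put $\tilde u=o$ outside $\Omega$. This is a Lipschitz map on $X$ that equals $u$ near $\operatorname{supp}\eta$. Put $h=|d\tilde u|$.

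Add (6) and (7), and apply Lemma 7 to $\tilde u$. Up to $O(t^\infty)$,
$$\begin{aligned}\int A_t\Delta\eta&\ge\int\eta\big(h^2+P_t(h^2)-2\exp(-Kt)\,hP_th\big)\\&=\iint\eta(x)\big(h(x)-h(y)\big)^2p_t+2\big(1-\exp(-Kt)\big)\int\eta\,hP_th .\end{aligned}$$
By Lemma 1,
$$\limsup_{t\to0}\frac1t\iint\eta(x)\big(h(x)-h(y)\big)^2p_t\le\int e\,\Delta\eta-2K\int\eta e.\tag{19}$$

Let $\zeta$ be Lipschitz with compact support in $\{\eta>0\}$. By (19), the quantity $t^{-1}\int\zeta h\,(\zeta h-P_t(\zeta h))$ stays bounded. The spectral theorem gives $\zeta h\in W^{1,2}$.

Since $\eta$ is arbitrary, $|du|\in W^{1,2}_{\rm loc}$. The left side of (19) then equals $2\int\eta|\nabla h|^2$, which proves (3). This completes the proof of Theorem A. ∎

### Proof of Theorem C

The energy is convex and lower semicontinuous on the $\mathrm{CAT}(0)$ space $L^2(X;Y)$. Let $\mathcal R_su$ be the minimizer of
$$w\mapsto E(w)+\frac1{2s}\int d_Y^2(w,u).$$
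By [Ma], $u_s=\lim_k(\mathcal R_{s/k})^ku_0$, and the flow is a contraction in $L^2$.

Suppose first that $u$ has finite energy and takes values in a closed ball about $o$. Then so does $w=\mathcal R_su$, because the projection onto this ball is $1$-Lipschitz.

Vary $w$ towards a point $q$ of the ball, as in Lemma 3. The $\mathrm{CAT}(0)$ inequality gives
$$d_Y^2(w^\varepsilon,u)\le d_Y^2(w,u)-\varepsilon\psi\big(d_Y^2(w,u)+d_Y^2(w,q)-d_Y^2(u,q)\big)+O(\varepsilon^2\psi^2).$$
By minimality and Lemma 3, the map $w$ satisfies (4) with
$$S(x,y)=\frac1{2s}\Big(d_Y^2(w(x),u(x))+d_Y^2(w(x),w(y))-d_Y^2(u(x),w(y))\Big).$$
We indicate the map by a superscript. By (16),
$$S+S^*\ge\frac{(D^w)^2-D^wD^u}s\ge\frac{F^w-F^u}s .$$
By Lemma 7, $2|J_t^w|\le\exp(-2Kt)\,e(w)+P_te(w)$. Adding (6) and (7) for $w$ therefore gives
$$\int A_t^w\Delta\eta\ge\big(1-\exp(-2Kt)\big)\int\eta\,e(w)+\frac1s\int\eta\,(A^w_t-A^u_t).$$
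Divide by $t$ and use Lemma 1. We obtain
$$\int e(w)\,(1+2Ks-s\Delta)\eta\le\int e(u)\,\eta .$$

Assume $3|K|s<1$, and put
$$G_s=(1+2Ks-s\Delta)^{-1}=\int_0^\infty\exp\big(-(1+2Ks)r\big)P_{sr}\,dr .$$
For $0\le\psi\in\mathrm{Lip}_c(X)$, the function $\eta=G_s\psi$ is admissible in the global situation, by (H2). Since $G_s$ is symmetric, it follows that
$$e(\mathcal R_su)\le G_s\,e(u).$$

Now iterate this inequality. The operators $G_{s/k}^k$ converge strongly on $L^1$ to $\exp(-2Ks)P_s$. Applying (M3) on every open set proves the theorem for bounded $u_0$.

For general $u_0$, project onto balls about $o$ whose radii tend to infinity. The projected maps converge to $u_0$ in $L^2$, and their energy densities are at most $e(u_0)$. The contraction property and (M3) finish the proof. ∎

### Proof of Corollary D

In parts 1 and 3 the left side of (2) vanishes.

In part 1 each term on the right is nonnegative, so each vanishes. Apply Theorem B(3), and note that $e^2=|g|^2$ exactly when $g$ has rank at most one.

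In part 3 we have $e=|g|^2=n$. The claim follows from (2) and Theorem B(3).

For part 2, put $h=|du|\in L^2(X)$. Since $h$ is locally bounded and locally in $W^{1,2}$, inequality (3) extends by approximation to compactly supported Lipschitz test functions. Testing with $\zeta^2$, as in [SY, Si], gives
$$\int\zeta^2|\nabla h|^2\le4\int h^2|\nabla\zeta|^2 .$$
Let $\zeta\uparrow1$ with $\|\nabla\zeta\|_\infty\to0$. Then $h$ is constant.

A noncompact $\mathrm{RCD}(0,N)$ space has infinite measure, by the usual Bishop–Gromov argument (see [Si, §3]). So in that case $h=0$, and $u$ is constant by (M1). ∎

## References

- [AGS] L. Ambrosio, N. Gigli, G. Savaré, *Metric measure spaces with Riemannian Ricci curvature bounded from below*, Duke Math. J. 163 (2014).
- [AHT] L. Ambrosio, S. Honda, D. Tewodrose, *Short-time behavior of the heat kernel and Weyl's law on RCD\*(K,N) spaces*, Ann. Global Anal. Geom. 53 (2018).
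- [BH] M. Bridson, A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.
- [BS] E. Bruè, D. Semola, *Constancy of the dimension for RCD(K,N) spaces via regularity of Lagrangian flows*, Comm. Pure Appl. Math. 73 (2020).
- [Ch] J. Cheeger, *Differentiability of Lipschitz functions on metric measure spaces*, Geom. Funct. Anal. 9 (1999).
- [Da] E. B. Davies, *Non-Gaussian aspects of heat kernel behaviour*, J. London Math. Soc. 55 (1997).
- [De] Q. Deng, *Hölder continuity of tangent cones in RCD(K,N) spaces and applications to nonbranching*, Geom. Topol. 29 (2025).
- [DGPS] S. Di Marino, N. Gigli, E. Pasqualetto, E. Soultanis, *Infinitesimal Hilbertianity of locally CAT(κ)-spaces*, J. Geom. Anal. 31 (2021).
- [ES] J. Eells, J. H. Sampson, *Harmonic mappings of Riemannian manifolds*, Amer. J. Math. 86 (1964).
- [Fr] B. Freidin, *A Bochner formula for harmonic maps into non-positively curved metric spaces*, arXiv:1605.08461.
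- [FZ] B. Freidin, Y. Zhang, *A Liouville-type theorem and Bochner formula for harmonic maps into metric spaces*, arXiv:1805.04192.
- [Ge] L. Gennaioli, *Lipschitz continuity of harmonic maps between RCD(K,N) spaces and CAT(κ) spaces*, arXiv:2607.27010.
- [G1] N. Gigli, *Nonsmooth differential geometry*, Mem. Amer. Math. Soc. 251 (2018).
- [G2] N. Gigli, *On the regularity of harmonic maps from RCD(K,N) to CAT(0) spaces and related results*, Ars Inven. Anal. (2023), Paper No. 5.
- [GTa] N. Gigli, L. Tamanini, *Second order differentiation formula on RCD\*(K,N) spaces*, J. Eur. Math. Soc. 23 (2021).
- [GTy] N. Gigli, A. Tyulenev, *Korevaar–Schoen's energy on strongly rectifiable spaces*, Calc. Var. Partial Differential Equations 60 (2021).
- [HW] B.-X. Han, Z. Wang, *Lipschitz regularity of Sobolev maps from RCD(K,N) spaces to CAT(0) spaces*, arXiv:2610.39644.
- [HZZ] B.-X. Han, H.-C. Zhang, X.-P. Zhu, *Lipschitz regularity of harmonic map heat flows from RCD spaces into CAT(0) spaces*, arXiv:2608.03442.
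- [JLZ] R. Jiang, H. Li, H.-C. Zhang, *Heat kernel bounds on metric measure spaces and some applications*, Potential Anal. 44 (2016).
- [KS] N. Korevaar, R. Schoen, *Sobolev spaces and harmonic maps for metric space targets*, Comm. Anal. Geom. 1 (1993).
- [Ma] U. Mayer, *Gradient flows on nonpositively curved metric spaces and harmonic maps*, Comm. Anal. Geom. 6 (1998).
- [MN] A. Mondino, A. Naber, *Structure theory of metric measure spaces with lower Ricci curvature bounds*, J. Eur. Math. Soc. 21 (2019).
- [MS] A. Mondino, D. Semola, *Lipschitz continuity and Bochner–Eells–Sampson inequality for harmonic maps from RCD(K,N) spaces to CAT(0) spaces*, arXiv:2202.01590.
- [Sa] G. Savaré, *Self-improvement of the Bakry–Émery condition and Wasserstein contraction of the heat flow in RCD(K,∞) metric measure spaces*, Discrete Contin. Dyn. Syst. 34 (2014).
- [Si] Z. Sinaei, *Riemannian polyhedra and Liouville-type theorems for harmonic maps*, arXiv preprint, 2012.
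- [St] K.-T. Sturm, *A semigroup approach to harmonic maps*, Potential Anal. 23 (2005).
- [SY] R. Schoen, S.-T. Yau, *Harmonic maps and the topology of stable hypersurfaces and manifolds with non-negative Ricci curvature*, Comment. Math. Helv. 51 (1976).
- [ZZ] H.-C. Zhang, X.-P. Zhu, *Lipschitz continuity of harmonic maps between Alexandrov spaces*, Invent. Math. 211 (2018).
- [ZZZ] H.-C. Zhang, X. Zhong, X.-P. Zhu, *Quantitative gradient estimates for harmonic maps into singular spaces*, arXiv:1711.05245.
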